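# Abundance in numerical dimension zero in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth projective variety in characteristic $p>0$ with $\kappa_\sigma(K_X)=0$ has $\kappa(K_X)=0$, in every dimension and for every $p$. The same holds for $F$-pure pairs and for log canonical pairs with a log resolution, also over imperfect fields. The main tool is a semipositivity theorem that needs no nefness, finite generation or ordinarity on the fibres. It also gives the pseudo-effectivity of relative canonical divisors, the subadditivity of $\kappa_\sigma$, and new cases of Iitaka's conjecture.

## 1. Introduction

The abundance conjecture predicts $\kappa(K_X+\Delta)=\kappa_\sigma(K_X+\Delta)$ for projective log canonical pairs. In characteristic zero, the case $\kappa_\sigma=0$ is due to Nakayama [Na] for klt pairs, and to Campana–Koziarz–Păun [CKP] and Kawamata [Ka] for lc pairs. These proofs rest on Hodge theory.

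### Previous results in characteristic $p$

The case $\kappa_\sigma=0$ is known for surfaces [Ta]. For threefolds over perfect fields with $p>3$ it follows from the minimal model program and the known cases of abundance (see [BWX]). In arbitrary dimension, the results I know concern numerically trivial divisors. They assume that the field is algebraically closed, that $(X,\Delta)$ is strongly $F$-regular, and that the index of $K_X+\Delta$ is prime to $p$.

- Ejiri [E2] proved that $K_X+\Delta\equiv0$ implies $K_X+\Delta\sim_{\mathbb Q}0$ when the geometric generic Albanese fibre is strongly $F$-regular.
- Fan and Zhang [FZ, Theorem 1.1] removed the condition on the fibre. They proved that $K_X+\Delta+M\equiv0$ implies $K_X+\Delta+M\sim_{\mathbb Q}0$ for $M$ semiample.

Minimal models are not known to exist in higher dimension, and they need not be $F$-regular. So these results do not give Nakayama's theorem, even for smooth varieties.

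### New results

**Theorem A.** *Let $(X,\Delta)$ be a projective pair over an $F$-finite field of characteristic $p>0$. Assume that it is $F$-pure, or that it is log canonical and has a log resolution. Let $M$ be a semiample $\mathbb Q$-divisor, for example $M=0$. Then*
$$\kappa_\sigma(K_X+\Delta+M)=0\quad\Longrightarrow\quad\kappa(K_X+\Delta+M)=0 .$$
*In particular, $K_X+\Delta+M\equiv0$ implies $K_X+\Delta+M\sim_{\mathbb Q}0$.*

**Corollary 1.1.** *Let $X$ be a regular projective variety over any field of characteristic $p>0$.*

1. *If $\kappa_\sigma(K_X)=0$, then $\kappa(K_X)=0$.*
2. *If $-K_X$ is numerically equivalent to a semiample $\mathbb Q$-divisor, then it is semiample.*

Part (2) answers the question over imperfect fields posed in [FZ, Question 3(1)]. Theorem A does not cover lc pairs that are neither $F$-pure nor known to have a log resolution.

In the next two theorems the ground field is algebraically closed of characteristic $p$, and we assume:

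> $(\ast)$ $(X,\Delta)$ is a projective pair, $f\colon X\to Y$ is a surjective morphism to a smooth projective variety with generic point $\eta$, and the geometric generic fibre $(X_{\bar\eta},\Delta_{\bar\eta})$ is integral, normal and $F$-pure.

For example, $(\ast)$ holds if $\Delta=0$ and $X_{\bar\eta}$ is smooth and connected.

**Theorem B.** *Assume $(\ast)$. There is a Cartier divisor $H_*$ on $X$ such that*
$$h^0\big(X,\,r(K_{X/Y}+\Delta)+H+H_*+f^*B\big)\ \ge\ h^0\big(X_\eta,\,r(K_{X_\eta}+\Delta_\eta)+H\big)\cdot h^0(Y,B)$$
*for all $r>0$ with $r(K_X+\Delta)$ Cartier, all ample Cartier divisors $H$ on $X$, and all divisors $B$ on $Y$. Consequently:*

1. *If $K_{X_\eta}+\Delta_\eta$ is pseudo-effective, then so is $K_{X/Y}+\Delta$.*
2. $\kappa_\sigma(K_X+\Delta)\ge\kappa_\sigma(K_{X_\eta}+\Delta_\eta)+\kappa_\sigma(K_Y)$.

Statement (1) was known under finite generation and Frobenius stability hypotheses [E1], for non-uniruled fibres [P3], and for nef $K_{X_\eta}+\Delta_\eta$ [P1, E3]. Statement (2) is Nakayama's inequality. In characteristic $p$ it was known when the canonical divisor of the generic fibre is nef [E3]. Some condition on the geometric generic fibre is necessary [CEKZ].

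Call $D$ *abundant* if $\kappa(D)\ge0$ and $h^0(mD+H)=O(m^{\kappa(D)})$ for every $H$. This holds if $D$ is big or has a good minimal model.

**Theorem C.** *Assume $(\ast)$ and that $K_{X_\eta}+\Delta_\eta$ is abundant. Then*
$$\kappa(K_X+\Delta)\ge\kappa(K_{X_\eta}+\Delta_\eta)+\kappa(Y)$$
*in each of the following cases:*

1. *$Y$ is of general type;*
2. *$Y$ is a curve, $\kappa(K_{X_\eta}+\Delta_\eta)=0$, and $(X,\Delta)$ is $F$-pure.*

Unlike [P2, E1], case (1) needs no hypothesis on the Frobenius action on the cohomology or the canonical ring of the fibre.

### Method

Fujino, Fujisawa and Liu [FFL], following Ambro and Floris, prove that a numerically trivial moduli divisor is torsion in three steps. They cut the base down to a curve. They show that a semipositive line bundle of degree zero is flat. They then get finite order from Deligne's theorem on rank one local systems.

Our argument has a similar outline but concerns a single variety $X$, viewed as the generic fibre of a family over $\overline{\mathbb F}_p$. For $D=K_X+\Delta+M$, the numerically trivial divisor $D-N_\sigma(D)$ takes the place of the moduli divisor. Section 3 replaces Hodge-theoretic semipositivity. In Section 4 we cut down to a family of curves over a curve. There the Hodge index theorem replaces the curvature argument, and finiteness of $\operatorname{Pic}^\tau$ over a finite field replaces Deligne's theorem. This last step is the geometric form of the positivity of the Néron–Tate height.

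The induction in Section 3 is modelled on the Siu–Păun proof of invariance of plurigenera [Pă], combined with the minimal twist argument of Viehweg and Popa–Schnell [PS]. The use of the Frobenius trace for semipositivity follows [P1, E1, EP].

## 2. Conventions and quoted results

Varieties are integral. A *pair* $(X,\Delta)$ consists of a normal variety and an effective $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. We write $q=p^e$, and $\mathrm{Fr}$ for the absolute Frobenius.

### $F$-purity

A pair over an $F$-finite field is *$F$-pure* if
$$\mathcal O_X\to \mathrm{Fr}^e_*\mathcal O_X(\lfloor(q-1)\Delta\rfloor)$$
splits locally for infinitely many $e$. This includes $F$-pure pairs in the sense of [HW], sharply $F$-pure pairs and strongly $F$-regular pairs. It also includes simple normal crossing pairs with coefficients at most $1$.

$F$-purity is preserved by separable algebraic field extensions. It descends along any extension $K\subset k$ of $F$-finite fields. To see this, restrict a splitting over an affine open set $\operatorname{Spec}(R\otimes_Kk)$, and compose it with the map $R\otimes_Kk\to R$ given by a $K$-linear retraction $k\to K$.

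Let $X$ be normal over a perfect field $k$, and fix $K_X$. The trace of $\mathrm{Fr}^e$ is a nonzero additive map $T_e\colon k(X)\to k(X)$ satisfying
$$T_e(a^qb)=aT_e(b),\qquad T_e\big(\mathcal O_X(qD-(q-1)K_X)\big)\subset\mathcal O_X(D)$$
for every Weil divisor $D$. By duality, the splitting above exists at a point if and only if
$$T_e\colon \mathrm{Fr}^e_*\mathcal O_X(-\lfloor(q-1)(K_X+\Delta)\rfloor)\to\mathcal O_X$$
is surjective there.

### Numerical dimension

Let $D$ be a $\mathbb Q$-Cartier divisor on a normal projective variety. Then $\kappa_\sigma(D)$ is the largest integer $\ell\ge0$ such that
$$\liminf_m h^0(mD+H)/m^\ell>0$$
for some Cartier divisor $H$, and it is $-\infty$ if there is none. Here $m$ runs through the multiples of the index of $D$. We have $\kappa\le\kappa_\sigma$.

Both invariants are unchanged by field extensions under which the variety stays normal and integral. They are also unchanged by pullback along an alteration $\pi$ of normal projective varieties. For $\kappa$ one uses norms. For $\kappa_\sigma$ one embeds $\pi_*\mathcal O(H)$ in a sum of line bundles, as in [CHMS, §2]. These arguments work over any field.

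Over an algebraically closed field, $\kappa_\sigma(D)\ge0$ if and only if $D$ is pseudo-effective [CHMS, §2]. For a pseudo-effective $D$ on a smooth variety, and $H$ ample, put
$$N_\sigma(D)=\sum_\Gamma\sigma_\Gamma(D)\,\Gamma,\qquad \sigma_\Gamma(D)=\lim_{\varepsilon\downarrow0}\ \inf\{\operatorname{mult}_\Gamma D' : 0\le D'\sim_{\mathbb Q}D+\varepsilon H\}.$$

**Theorem 2.1** ([CHMS, Theorem 1.1]). *Let $D$ be a $\mathbb Q$-divisor on a smooth projective variety over an algebraically closed field of characteristic $p$. If $\kappa_\sigma(D)=0$, then $D\equiv N_\sigma(D)$.*

The components of $N_\sigma(D)$ are numerically independent [CHMS, §2]. Hence in Theorem 2.1 it is a $\mathbb Q$-divisor.

We also use de Jong's smooth projective alterations [dJ], and the fact that a numerically trivial line bundle on a projective variety over $\overline{\mathbb F}_p$ is torsion [Ke, Lemma 2.16].

## 3. Semipositivity up to a twist

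In this section $k$ is perfect, $(X,\Delta)$ is a projective pair of dimension $n$, and $f\colon X\to Y$ is a surjective morphism to a projective variety of dimension $d$. Put $K=k(Y)$. We assume only that the generic fibre $(X_\eta,\Delta_\eta)$ is $F$-pure.

Let $A_Y$ be a hyperplane section of $Y$, and put $A=f^*A_Y\ge0$. For a Weil divisor $D$ on $X$, define $K$-subspaces of $k(X)$ by
$$V(D)=H^0(X_\eta,D|_{X_\eta}),\qquad G(D)=K\cdot H^0(X,D)\subset V(D).$$
A product of subspaces means the span of the products of their elements. The space $G(D)$ increases with $D$, and $G(D)G(D')\subset G(D+D')$. Since $A_Y$ is ample, $G(D+cA)=V(D)$ for $c\gg0$.

**Lemma 3.1.** *We have $T_e\big(G(qD-(q-1)(K_X+dA))\big)\subset G(D)$.*

*Proof.* The elements of $H^0(Y,A_Y)$ generate the field $K$, so their differentials span $\Omega_{K/k}$. Hence we can choose a $p$-basis $y_1,\dots,y_d$ of $K$ among them. The monomials $y^\alpha$ with $0\le\alpha_i<q$ form a basis of $K$ over $K^q$, and they lie in $H^0(X,(q-1)dA)$.

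Let $h\in H^0(X,qD-(q-1)(K_X+dA))$ and $a=\sum a_\alpha^qy^\alpha\in K$. Then $T_e(ah)=\sum a_\alpha T_e(y^\alpha h)$, and each $T_e(y^\alpha h)$ lies in $H^0(X,D)$. ∎

**Proposition 3.2.** *Put $N=K_X+\Delta+(d+1)A$. Let $H_0$ be an effective ample Cartier divisor such that $H^0(X,H_0)$ generates the field $k(X)$. Let $P=rN+H_1$, where $r$ is a positive integer, $rN$ is Cartier, and $H_1$ is an ample Cartier divisor. Then*
$$\dim_KG\big(P+K_X+dA+(n+1)H_0\big)\ge\dim_KV(P).$$

*Proof.* **Step 1: choices.** Write $q-1=rt+\rho$ with $0\le\rho<r$, and put
$$Q=tH_1-\lfloor\rho N\rfloor,\qquad L=\lfloor(q-1)N\rfloor=tP-Q.$$
There are finitely many possibilities for $\rho$, and the generic fibre is $F$-pure. So we can fix a large $e$ such that $t\ge1$, the sheaf $\mathcal O_X(Q)$ is globally generated, and
$$T=T_e\colon\mathrm{Fr}^e_*\mathcal O_X(-L)\to\mathcal O_X$$
is surjective along $X_\eta$. Since $\Delta\ge0$,
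$$L\ge(q-1)(K_X+(d+1)A).\tag{1}$$

Now let $H$ be a sufficiently large multiple of $H_0$. Then:

- (a) $G(H)=V(H)$;
- (b) $V(qH)=V(H)^q$, the $q$-fold product of subspaces;
- (c) $V(H)=T(V(qH-L))$;
- (d) $V(qH-L)=V(qH-tP)\cdot H^0(X,Q)$.

Property (a) holds because $f_*\mathcal O_X(H)$ is globally generated, and (b) is standard. Properties (c) and (d) follow from Serre vanishing on $X_\eta$, applied to the kernels of $T$ and of $H^0(X,Q)\otimes_k\mathcal O_{X_\eta}\to\mathcal O_{X_\eta}(Q)$.

**Step 2: induction.** We claim that for all $s\in V(P)$ and $j\ge0$,
$$U_j:=s^jV(H)\subset G(jP+H).\tag{2}$$
The case $j=0$ is (a). Let $j\ge1$, and assume (2) for $j-1$.

We have $s^tV(qH-tP)\subset V(qH)$. So (b), (c) and (d) give
$$U_j=T\big(s^{qj}\,V(qH-tP)\,H^0(X,Q)\big)\subset T\big(s^{qj-t}\,V(H)^q\,H^0(X,Q)\big).$$
Since $qj-t=t(j-1)+(q-t)j$, this says
$$U_j\subset T\big(U_{j-1}^{\,t}\,U_j^{\,q-t}\,H^0(X,Q)\big).\tag{3}$$

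Let $c\ge0$ be the least integer with $U_j\subset G(jP+H+cA)$. Suppose $c\ge1$. The product inside $T$ in (3) lies in $G(D')$, where
$$D'=t((j-1)P+H)+(q-t)(jP+H+cA)+Q=q(jP+H)-L+(q-t)cA.$$
As $tc\ge1$, we have $(q-t)c-(q-1)\le q(c-1)$. Together with (1), this gives
$$D'\le q\big(jP+H+(c-1)A\big)-(q-1)(K_X+dA).$$
By (3) and Lemma 3.1, $U_j\subset G(jP+H+(c-1)A)$. This contradicts the minimality of $c$. Hence $c=0$, which proves (2).

**Step 3: removing $H$.** Choose $q'=p^{e'}$ so large that there is a nonzero $v\in H^0(X,K_X+q'H_0-H)$. Choose also a nonzero $h\in H^0(X,H)$.

As in Lemma 3.1, $k(X)$ has a basis over $k(X)^{q'}$ contained in $H^0(X,nq'H_0)$. Since $T_{e'}\ne0$, some element $x$ of this basis satisfies $u:=T_{e'}(hvx)\ne0$.

For every $s\in V(P)$, (2) gives
$$s^{q'}hvx\in G\big(q'(P+(n+1)H_0)+K_X\big).$$
By Lemma 3.1,
$$su=T_{e'}(s^{q'}hvx)\in G\big(P+K_X+dA+(n+1)H_0\big).$$
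Multiplication by $u$ is injective and $K$-linear, so the proposition follows. ∎

**Corollary 3.3.** *Let $M$ be a nef $\mathbb Q$-Cartier divisor on $X$. If $(K_X+\Delta+M)|_{X_\eta}$ is pseudo-effective, then $K_X+\Delta+M+(d+1)A$ is pseudo-effective.*

*Proof.* Fix a rational $\varepsilon>0$. Apply Proposition 3.2 with $H_1=r(M+\varepsilon H_0)$ and $r$ large and divisible. Then $V(P)\ne0$. So
$$r(N+M+\varepsilon H_0)+K_X+dA+(n+1)H_0$$
is linearly equivalent to an effective divisor. Let $r\to\infty$, and then $\varepsilon\to0$. ∎

## 4. From semipositivity to finite order

The first lemma is the characteristic $p$ counterpart of [FFL, Lemma 5.1].

**Lemma 4.1.** *Let $Z$ be a normal projective variety of dimension at least $2$ over an algebraically closed field of characteristic $p$. Let $S$ be an effective ample Cartier divisor and $\mathcal L$ a numerically trivial line bundle. If $\mathcal L|_S$ is torsion, then so is $\mathcal L$.*

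*Proof.* We may assume that $\mathcal L|_S$ is trivial. The morphism $\mathrm{Fr}^e$ of the scheme $qS$ factors through $S$, so $\mathcal L^q|_{qS}$ is trivial.

The bundle $\mathcal L^{-1}(S)$ is ample. By the Enriques–Severi–Zariski lemma, $H^1(Z,\mathcal L^q(-qS))=0$ for $q\gg0$. Hence $\mathcal L^q$ has a nonzero section. Being numerically trivial, it is trivial. ∎

The next lemma lets us restrict pseudo-effective classes over a countable field.

**Lemma 4.2.** *Let $\mathcal L$ be a pseudo-effective line bundle on a projective variety $W$ over an algebraically closed field. Let $S$ be an integral member of a base point free linear system. Then $\mathcal L|_S$ is pseudo-effective.*

*Proof.* Let $\mathcal H$ be ample and $a>0$. Some positive power $\mathcal N$ of $\mathcal L^a\otimes\mathcal H$ has a nonzero section. It restricts to a nonzero section on a general member of the system. The members form a flat family, so $H^0(S,\mathcal N|_S)\ne0$ by semicontinuity. As $S$ is integral and $a$ is arbitrary, the claim follows. ∎

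**Proposition 4.3.** *Let $g\colon W\to B$ be a surjective morphism of projective varieties over $\overline{\mathbb F}_p$ whose generic fibre $W_\eta$ is smooth and geometrically connected. Let $\mathcal L$ be a pseudo-effective line bundle on $W$ with $\mathcal L|_{W_\eta}\equiv0$. Then $\mathcal L|_{W_\eta}$ is torsion.*

*Proof.* We use induction on $\dim W$. We may normalize $W$ and $B$. The case $\dim W_\eta=0$ is trivial, and the case $\dim B=0$ was recalled in Section 2.

*Case 1: $\dim W_\eta\ge2$.* Let $S$ be a general hyperplane section of $W$. It is integral. The hyperplanes defined over $\overline{\mathbb F}_p$ are Zariski dense among those defined over the function field of $B$. So by Bertini's theorem we may take $S_\eta$ smooth and geometrically connected.

By Lemma 4.2 and induction, $\mathcal L|_{S_\eta}$ is torsion. Now apply Lemma 4.1 to $W_{\bar\eta}$.

*Case 2: $\dim W_\eta=1$ and $\dim B\ge2$.* Choose a dense open set $B^\circ$ over which $g$ is smooth with geometrically connected fibres and the relative Jacobian $J$ has constant $p$-rank. The bundle $\mathcal L$ defines a section $\lambda\colon B^\circ\to J$. We must show that $\lambda$ is torsion.

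Let $B'$ be a general hyperplane section of $B$, and put $S=g^{-1}(B')$. By Bertini's theorem [Jo, Théorème 6.3], $B'$ is integral and $S$ is irreducible. Also $S$ is generically reduced, since it is smooth over $B'\cap B^\circ$. It has no embedded points, since it is a Cartier divisor on a normal variety. Thus $S$ is integral. By Lemma 4.2 and induction, $\lambda$ is killed on $B'\cap B^\circ$ by some integer $a>0$.

The group scheme $J[a]$ is finite and flat, so specialization maps between its geometric fibres are surjective on points. All these fibres have the same number of points, because the $p$-rank is constant. The specialization maps are therefore group isomorphisms. Hence $\lambda(x)$ has the same order for all closed points $x\in B'\cap B^\circ$.

Fix one such section $B'_0$, and call this order $a_0$. Since $\dim B'_0\ge1$, a general $B'$ meets $B'_0\cap B^\circ$. So the order along $B'$ is also $a_0$. Thus $a_0\lambda$ vanishes on a dense set of points, and $a_0\lambda=0$.

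*Case 3: $\dim W_\eta=\dim B=1$.* Resolve the singularities of the surface $W$. Let $\Phi$ be a fibre, and let $\mathcal L\equiv P+N$ be the Zariski decomposition [Bă, Chapter 14]. Here $P$ is a nef $\mathbb Q$-divisor and $N\ge0$.

From $\mathcal L\cdot\Phi=0$ we get $P\cdot\Phi=N\cdot\Phi=0$. So $N$ is vertical. Since $P^2\ge0$ and $\Phi^2=0$, the Hodge index theorem gives $P\equiv c\Phi$ with $c\in\mathbb Q$.

Over $\overline{\mathbb F}_p$, numerical equivalence implies $\mathbb Q$-linear equivalence. Hence $\mathcal L\sim_{\mathbb Q}N+c\Phi$, and $\mathcal L|_{W_\eta}$ is torsion. ∎

**Models.** We will use the following construction twice. Let $B$ be a normal projective variety over $\overline{\mathbb F}_p$, and let $Z$ be a normal projective variety over its function field. Given finitely many line bundles on $Z$, there is a normal projective $W\to B$ with generic fibre $Z$ to which they all extend. The globally generated ones can be extended to globally generated bundles.

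Indeed, write each of the other bundles as a difference of very ample ones. Then normalize the closure of $Z$ in the corresponding product of projective spaces over $B$. By adding one more factor, we can also extend a given $B$-morphism from $Z$ to a projective $B$-scheme.

**Proposition 4.4.** *Let $g\colon W\to B$ be a surjective morphism of normal projective varieties over $\overline{\mathbb F}_p$. Let $D$ be a pseudo-effective $\mathbb Q$-Cartier divisor on $W$. If $\kappa_\sigma(D|_{W_\eta})=0$, then $\kappa(D|_{W_\eta})=0$.*

*Proof.* Let $K$ be the function field of $B$. Take a smooth projective alteration of an irreducible component of $(W_{\bar\eta})_{\rm red}$. It descends to a smooth, geometrically connected variety $Z$ over a finite extension $K'$ of $K$, with an alteration $Z\to W_\eta$.

We have $\kappa_\sigma(D|_{Z_{\bar K}})=0$. By Theorem 2.1,
$$D|_{Z_{\bar K}}\equiv E:=N_\sigma(D|_{Z_{\bar K}}),$$
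and $E$ is an effective $\mathbb Q$-divisor. Enlarge $K'$ so that every component of $E$ is defined over it.

Replace $B$ by its normalization in $K'$. Replace $W$ by a model of $Z$ that maps to $W$ and on which $E$ extends to a $\mathbb Q$-Cartier divisor $\mathcal E$. Replace $D$ by its pullback. This changes neither the hypotheses nor the conclusion. After subtracting a pullback from $B$, we may assume $\mathcal E\le\overline E$, where $\overline E$ is the closure of $E$.

Let $H$ be ample on $W$ and let $0<\delta<1$ be rational. For each rational $\varepsilon>0$, choose $0\le D_\varepsilon\sim_{\mathbb Q}D+\varepsilon H$. By the definition of $N_\sigma$ on the geometric generic fibre, for all small $\varepsilon$ we have
$$D_\varepsilon\ge(1-\delta)\overline E\ge(1-\delta)\mathcal E.$$
Letting $\varepsilon\to0$ and then $\delta\to0$, we see that $D-\mathcal E$ is pseudo-effective.

It is also numerically trivial on $Z$. By Proposition 4.3, $D|_Z\sim_{\mathbb Q}E\ge0$. Hence $0\le\kappa(D|_Z)\le\kappa_\sigma(D|_Z)=0$. ∎

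## 5. Proof of Theorem A

Let $k$ be the ground field and put $D=K_X+\Delta+M$.

**Reduction to the $F$-pure case.** Suppose that $(X,\Delta)$ is lc with a log resolution $\pi\colon X'\to X$. Let $\Delta'$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Then $(X',\Delta')$ is $F$-pure, and
$$K_{X'}+\Delta'+\pi^*M=\pi^*D+E$$
with $E\ge0$ exceptional. This divisor has the same $\kappa$ as $D$. It also has the same $\kappa_\sigma$, because
$$H^0(X',m(\pi^*D+E)+H')\subset H^0(X,mD+\pi_*H').$$
So we may assume that $(X,\Delta)$ is $F$-pure.

**Reduction to a function field.** Pass to the separable closure of $k$ and to a connected component of $X$. By Section 2, this affects neither the hypotheses nor the conclusion. Now $k\supset\overline{\mathbb F}_p$.

The data $X,\Delta,M$ descend to a subfield $K\subset k$ that is finitely generated over $\overline{\mathbb F}_p$. Normality, the $\mathbb Q$-Cartier property, semiampleness and $F$-purity all descend, while $\kappa$ and $\kappa_\sigma$ are unchanged. So we may assume that $k$ is the function field of a normal projective variety $B$ over $\overline{\mathbb F}_p$.

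**Conclusion.** Choose a normal projective model $g\colon W\to B$ of $X$ on which $K_X+\Delta$ extends to a $\mathbb Q$-Cartier divisor $\mathcal N$ and $M$ extends to a semiample $\mathbb Q$-divisor $\mathcal M$. We may take $K_X=K_W|_X$. Then $\Delta_W:=\mathcal N-K_W$ restricts to $\Delta$ on the generic fibre. After adding a pullback from $B$ to $\mathcal N$, we have $\Delta_W\ge0$.

Thus $(W,\Delta_W)$ is a pair with $F$-pure generic fibre. By Corollary 3.3, there is a Cartier divisor $C$ on $B$ such that
$$K_W+\Delta_W+\mathcal M+g^*C$$
is pseudo-effective. Its restriction to $X$ is $D$, so Proposition 4.4 gives $\kappa(D)=0$.

Finally, if $D\equiv0$ then $\kappa_\sigma(D)=0$. An effective numerically trivial divisor is zero, so $D\sim_{\mathbb Q}0$. ∎

*Proof of Corollary 1.1.* The data descend to a finitely generated field. Such a field is $F$-finite, and the descended variety is regular, hence $F$-pure. For (1), apply Theorem A with $\Delta=M=0$. For (2), take $\Delta=0$ and $M$ semiample with $M\equiv-K_X$. ∎

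## 6. Proof of Theorem B

Keep the notation $n,d,K,A_Y,A,V,G$ of Section 3, and let $H_0$ be a hyperplane section of $X$. We remove the twist in Proposition 3.2 by a Frobenius base change.

**The base change.** Let $\varphi\colon Y'\to Y$ be $\mathrm{Fr}^e$, with the $k$-structure on $Y'$ that makes $\varphi$ a $k$-morphism. Its function field is $K'=K^{1/q}$. Let $A_{Y'}$ be the copy of $A_Y$ on $Y'$, so that $\varphi^*A_Y=qA_{Y'}$.

Since $Y$ is smooth, $\varphi$ is finite, flat and Gorenstein. The scheme $X\times_YY'$ is flat over $X$, and $k(X)\otimes_KK'$ is a field by $(\ast)$. So this scheme is integral. Let $X'$ be its normalization, with maps $w\colon X'\to X$ and $f'\colon X'\to Y'$. The generic fibre of $f'$ is $X_\eta\otimes_KK'$, which was already normal.

Over the smooth locus of $X$, the fibre product is Gorenstein. Its dualizing sheaf there is the tensor product of the pullbacks of $\omega_X$ and $\omega_{Y'/Y}$. Hence, for a suitable choice of $K_{X'}$,
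$$K_{X'}+\Delta'=w^*(K_{X/Y}+\Delta)+f'^*K_{Y'},\qquad\Delta'=w^*\Delta+C,$$
where $C\ge0$ is the conductor divisor. It does not meet the generic fibre. So $(X',\Delta')$ is a pair with $F$-pure generic fibre.

**Sections on $X'$.** Fix $r$ and $H$ as in the theorem, and put
$$a=h^0\big(X_\eta,r(K_{X_\eta}+\Delta_\eta)+H\big).$$
Apply Proposition 3.2 to $f'$, with $w^*H$ in place of $H_1$ and $w^*H_0+f'^*A_{Y'}$ in place of $H_0$. We obtain $a$ global sections, linearly independent over $K'$, of
$$K_{X'}+w^*\big(r(K_{X/Y}+\Delta)+H+(n+1)H_0\big)+f'^*R,$$
where $R=r(K_{Y'}+(d+1)A_{Y'})+(d+n+1)A_{Y'}$.

As a divisor on the scheme $Y'=Y$, $R$ does not depend on $e$. Take $e$ so large that $\varphi^*A_Y-R$ is linearly equivalent to an effective divisor. We then have $K'$-independent sections
$$s_1,\dots,s_a\in H^0(X',K_{X'}+w^*\Theta),\qquad\Theta=r(K_{X/Y}+\Delta)+H+(n+1)H_0+A.$$

**Descent to $X$.** On $X_\eta$, the Grothendieck trace $\operatorname{Tr}_w\colon w_*\omega_{X'}\to\omega_X$ is a nonzero map $\omega_{X_\eta}\otimes_KK'\to\omega_{X_\eta}$. Since $\operatorname{End}(\omega_{X_\eta})=K$, it equals $\mathrm{id}\otimes\tau$ for a nonzero $K$-linear map $\tau\colon K'\to K$.

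As in Lemma 3.1, there is a basis $(y_\alpha)$ of $K'$ over $K$ contained in $H^0(Y',d\varphi^*A_Y)$. Then
$$\operatorname{Tr}_w(y_\alpha s_i)\in H^0(X,K_X+\Theta+dA).$$
The functionals $\tau(y_\alpha\,\cdot\,)$ form a basis of $\operatorname{Hom}_K(K',K)$. So each $s_i$, viewed in $V(K_X+\Theta)\otimes_KK'$, lies in $G(K_X+\Theta+dA)\otimes_KK'$. Therefore
$$\dim_KG(K_X+\Theta+dA)\ge a.$$

Choose a Cartier divisor $H_*\ge K_X+(n+1)H_0+(d+1)A$. It does not depend on $r$ or $H$. We have shown that $r(K_{X/Y}+\Delta)+H+H_*$ has $a$ global sections that are independent over $K$. Their products with a $k$-basis of $H^0(Y,B)$ are independent over $k$. This proves the inequality.

For (1), take $B=0$ and $H=r\varepsilon H_0$, and let $r\to\infty$ and then $\varepsilon\to0$. For (2), take $B=rK_Y+B_0$, with $H$ and $B_0$ fixed and sufficiently ample. ∎

## 7. Proof of Theorem C

By Theorem B, $K_{X/Y}+\Delta$ is pseudo-effective. We descend it to the base of the relative Iitaka fibration. This is a characteristic-free version of an argument of Nakayama [Na, Chapter V].

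Put $K=k(Y)$ and $\kappa=\kappa(K_{X_\eta}+\Delta_\eta)$. Choose $b>0$ and a Cartier divisor $N\sim b(K_{X/Y}+\Delta)$ such that $H^0(X_\eta,N)$ contains $1$ and elements $z_1,\dots,z_\kappa$ algebraically independent over $K$.

Take a projective model over $Y$ of the algebraic closure of $K(z_1,\dots,z_\kappa)$ in $k(X)$. Flatten the rational map from $X$ to this model [RG]. Pull back to a smooth alteration of the base, then reduce and normalize. We obtain
$$X'\xrightarrow{\,g\,}Z\xrightarrow{\,h\,}Y$$
with the following properties:

- $X'\to X$ is an alteration and $X'$ is normal;
- $Z$ is smooth and projective of dimension $\kappa+\dim Y$;
- $g$ is equidimensional, with geometrically irreducible generic fibre $X'_\zeta$.

Write $N$ also for its pullback to $X'$. Its restriction to $X'_\eta$ is still abundant. In case (2) we simply take $X'=X$ and $Z=Y$.

Let $D$ be the largest $\mathbb Q$-divisor on $Z$ with $E:=N-g^*D\ge0$. Over each prime divisor of $Z$ there is then a prime divisor of $X'$ not contained in $E$. It follows that $1,z_1,\dots,z_\kappa$ are sections of $D$ on $Z_\eta$. So $D|_{Z_\eta}$ is big. After multiplying $N$ and $b$ by a positive integer, we may assume that $D$ is integral.

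**Claim.** *For every effective ample Cartier divisor $H$ on $X'$ there is $m_1$ such that*
$$H^0(X',mN+H)\subset H^0(X',mg^*D+m_1E+H)\quad\text{for all }m\ge0 .$$

*Proof.* Consider the $k(Z)$-vector space $\Lambda=\bigcup_mH^0(X'_\zeta,mE+H)$. Suppose it contains $a$ independent elements. Since $D|_{Z_\eta}$ is big, we can multiply them by a common nonzero element of $k(Z)$ so that they lie in $H^0(X'_\eta,m'N+H)$ for some $m'$. Multiplying further by monomials in the $z_i$ gives
$$h^0(X'_\eta,(m'+j)N+H)\ge a\binom{j+\kappa}{\kappa}\quad\text{for all }j\ge0 .$$
Abundance therefore bounds $a$. So $\Lambda$ is finite-dimensional, and $\Lambda=H^0(X'_\zeta,m_0E+H)$ for some $m_0$. This bounds the poles along the components of $E$ that dominate $Z$.

Next let $\Gamma$ be a component of $E$ lying over a prime divisor $Q\subset Z$. Choose a prime divisor $\Gamma'$ over $Q$ that is not in $E$. Let $\widehat{\mathcal O}$ be the completion of $\mathcal O_{Z,Q}$.

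The scheme $X'\times_Z\operatorname{Spec}\widehat{\mathcal O}$ is normal by excellence. It is flat over $\widehat{\mathcal O}$ with irreducible generic fibre, so it is integral. Thus $\operatorname{ord}_\Gamma$ and $\operatorname{ord}_{\Gamma'}$, divided by their ramification indices, define norms on $\Lambda\otimes_{k(Z)}\operatorname{Frac}\widehat{\mathcal O}$.

All norms on a finite-dimensional space over a complete field are equivalent. So there is a constant $c$ such that, for $v\in\Lambda$,
$$\operatorname{ord}_{\Gamma'}v\ge-\operatorname{mult}_{\Gamma'}H\quad\Longrightarrow\quad\operatorname{ord}_\Gamma v\ge-c.$$
Apply this to $v=\theta^ms$, where $s\in H^0(X',mN+H)$ and $\theta$ is a local equation of $D$ at $Q$. Since $E$ has finitely many components, the claim follows. ∎

Since $N$ is pseudo-effective, we can choose $H$ so that the left side of the Claim is nonzero for all large $m$. Then
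$$H^0\big(Z,\,g_*\mathcal O_{X'}(m_1E+H)\otimes\mathcal O_Z(mD)\big)\ne0\quad\text{for }m\gg0.$$
The fixed torsion-free sheaf here embeds in a sum of copies of one line bundle. Hence $D$ is pseudo-effective.

**Case (1).** Since $K_Y$ and $D|_{Z_\eta}$ are big, $D+c\,h^*K_Y$ is big for $c\gg0$. Taking a convex combination with $D$ shows that $D+b\,h^*K_Y$ is big. The pullback of $b(K_X+\Delta)$ to $X'$ is linearly equivalent to $g^*(D+b\,h^*K_Y)+E$. Hence $\kappa(K_X+\Delta)\ge\dim Z=\kappa+\dim Y$.

**Case (2).** Genus $0$ is trivial, and genus at least $2$ is case (1). Let $Y$ be elliptic, so that $N\sim b(K_X+\Delta)$. If $\deg D>0$, then $\kappa(N)\ge1$.

If $\deg D=0$, the Claim shows that $h^0(X,mN+H)$ is bounded for every $H$, because line bundles of degree zero on $Y$ form a bounded family. So $\kappa_\sigma(K_X+\Delta)=0$, and Theorem A gives $\kappa(K_X+\Delta)=0$. ∎
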